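\documentclass[12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\divT}{\operatorname{div}_T}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Michael-Simon and Hardy inequalities of higher order]
{Michael-Simon and Hardy inequalities for sign-changing higher order mean curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Sobolev inequality of Michael-Simon and Allard from the mean curvature to the $k$-th mean curvature $\sigma_k$ of a hypersurface of $\R^{n+1}$. As in the classical case, the constant is universal and nothing is assumed on the sign of $\sigma_k$. We only require $\sigma_1,\dots,\sigma_{k-1}\geq0$, and we show that the last of these conditions cannot be omitted. In particular, the $L^1$ norm of the scalar curvature controls the total mean curvature and the area of every closed mean-convex hypersurface of dimension $n\geq3$. The inequalities of Chang and Wang required $\sigma_1,\dots,\sigma_{k+1}\geq0$. The proof rests on a monotonicity formula for $\sigma_{k-1}$ which holds although the associated Newton tensor has no sign. We also establish Hardy and Hardy-Sobolev inequalities under the same hypothesis.
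\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this article we prove Sobolev and Hardy inequalities on hypersurfaces of Euclidean space in which the role of the mean curvature is played by an elementary symmetric function $\sigma_k$ of the principal curvatures. Their constants depend only on the dimension, and $\sigma_k$ is allowed to change sign. For $k=1$ they reduce to the case $p=1$ of the universal inequalities studied by Cabr\'e and Miraglio~\cite{CM}.

Throughout the paper, $M$ is a smooth immersed $n$-dimensional hypersurface of $\R^{n+1}$, without boundary but not necessarily complete, with a chosen unit normal~$\nu$. We write $\nabla_T$ for the tangential gradient, and $\sigma_j$ for the $j$-th elementary symmetric function of the principal curvatures. Thus $\sigma_0=1$, $\sigma_1=H$ is the mean curvature, and $2\sigma_2=\mathrm{Scal}$ is the scalar curvature. We say that $M$ is \textit{$j$-convex} if $\sigma_1,\dots,\sigma_j\geq0$. Every hypersurface is $0$-convex, and $1$-convex means mean-convex.

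Our starting point is the following classical result.

\begin{theorem}[Allard~\cite{A}, Michael-Simon~\cite{MS}]\label{thm_MS}
Let $n\geq2$. For every hypersurface $M$ and every $\varphi\in C^1_c(M)$,
\begin{equation}\label{ms}
\left(\int_M\abs{\varphi}^{\frac n{n-1}}dV\right)^{\frac{n-1}{n}}\leq C\int_M\big(\abs{\nabla_T\varphi}+\abs{H\varphi}\big)\,dV,
\end{equation}
where $C$ depends only on $n$.
\end{theorem}

When $M$ is closed and $\varphi\equiv1$, \eqref{ms} bounds the area by the total absolute mean curvature. On boundaries of convex bodies this is the first of a chain of bounds, the Alexandrov-Fenchel inequalities
\begin{equation}\label{af}
\left(\int_M\sigma_l\,dV\right)^{\frac1{n-l}}\leq C\left(\int_M\sigma_k\,dV\right)^{\frac1{n-k}},\qquad 0\leq l<k\leq n-1,
\end{equation}
whose best constants are attained by spheres~\cite{Sch}. What makes Theorem~\ref{thm_MS} useful is that it needs no convexity. It is a long-standing problem to decide how much convexity the rest of the chain needs; see~\cite{CW1,Gl,GL}.

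Trudinger~\cite{Tr} stated \eqref{af} for $k$-convex domains, but his argument is incomplete, as pointed out in~\cite{GL}. Guan and Li~\cite{GL} proved it, with the best constant, for $k$-convex domains that are star-shaped. Recent sharp results cover spiral-star-shaped domains~\cite{Li}, a class of axisymmetric hypersurfaces~\cite{SW}, and, for $k=n-1$, embedded $(n-1)$-convex topological spheres~\cite{LL1}. For $k=1$ and $n=2$, the best constant in the inequality with $\abs H$ has just been found for all closed embedded surfaces~\cite{FM,LL2,LW}.

For $k\geq2$ and with no global condition on $M$, the closest results to ours are those of Chang and Wang~\cite{CW2}. Extending the optimal transport proof of~\eqref{ms} by Castillon~\cite{Cas}, they obtained \eqref{af} with a dimensional constant for $(k+1)$-convex domains. Under the same hypothesis, sharp bounds for the enclosed volume are given in~\cite{CW3,Q}, and Wang~\cite{W} proved a Sobolev inequality involving derivatives of $\varphi$ up to order $k$. For $k=1$ their hypothesis would read $H\geq0$ and $\mathrm{Scal}\geq0$, two conditions which Theorem~\ref{thm_MS} does not need.

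Our main result removes both of these conditions for every $k$. To state it, we introduce the energy
\begin{equation}\label{energy}
\E_k(\varphi):=\sum_{j=0}^{k}\int_M\abs{\sigma_j}\abs{\varphi}^{j}\abs{\nabla_T\varphi}^{k-j}\,dV.
\end{equation}

\begin{theorem}\label{thm_main}
Let $0\leq l<k\leq n-1$ and let $M$ be a $(k-1)$-convex hypersurface of $\R^{n+1}$. Then, for every $\varphi\in C^1_c(M)$,
\begin{equation}\label{main}
\left(\int_M\sigma_l\abs{\varphi}^{k\frac{n-l}{n-k}}\,dV\right)^{\frac{n-k}{n-l}}\leq C\,\E_k(\varphi),
\end{equation}
where $C$ depends only on $n$.
\end{theorem}

For $k=1$ the hypothesis is empty and \eqref{main} is exactly \eqref{ms}. For $k=2$ it states that on every mean-convex hypersurface of dimension $n\geq3$
\begin{equation*}
\begin{split}
&\left(\int_M\abs{\varphi}^{\frac{2n}{n-2}}dV\right)^{\frac{n-2}{n}}+\left(\int_M H\abs{\varphi}^{\frac{2(n-1)}{n-2}}dV\right)^{\frac{n-2}{n-1}}\\
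&\hspace{3cm}\leq C\int_M\big(\abs{\nabla_T\varphi}^2+H\abs{\varphi}\abs{\nabla_T\varphi}+\abs{\mathrm{Scal}}\varphi^2\big)\,dV.
\end{split}
\end{equation*}
Taking $\varphi\equiv1$ in Theorem~\ref{thm_main}, we obtain the following.

\begin{corollary}\label{cor_closed}
Let $0\leq l<k\leq n-1$ and let $M$ be a closed $(k-1)$-convex hypersurface of $\R^{n+1}$. Then
\begin{equation}\label{closed}
\left(\int_M\sigma_l\,dV\right)^{\frac1{n-l}}\leq C\left(\int_M\abs{\sigma_k}\,dV\right)^{\frac1{n-k}},
\end{equation}
where $C$ depends only on $n$.
\end{corollary}

This contains \eqref{af}, with a dimensional constant, for $k$-convex hypersurfaces. The point of \eqref{closed}, however, is that $\sigma_k$ may change sign. For instance, mean-convex hypersurfaces may contain large minimal pieces, on which $\sigma_2<0$ at every nonflat point. One may ask whether \eqref{closed} holds on all closed hypersurfaces once $\sigma_l$ is replaced by $\abs{\sigma_l}$, which is the form considered by Glaudo~\cite{Gl}. It does not, and the degree of convexity in our results is the least possible.

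\begin{proposition}\label{prop_optimal}
Let $2\leq k\leq n-1$. There is a sequence of closed embedded $(k-2)$-convex hypersurfaces of $\R^{n+1}$ along which $\int\abs{\sigma_k}\,dV$ stays bounded, while the integral of the positive part of $\sigma_{k-1}$ tends to infinity.
\end{proposition}

Let us explain the difficulty and the idea of the proof. The curvatures $\sigma_{k-1}$ and $\sigma_k$ are linked by the Newton tensor $T_{k-1}$, in the same way as the area and the mean curvature are linked by the metric. Optimal transport and the ABP method~\cite{Br} need this tensor to be nonnegative, which is the case on $k$-convex hypersurfaces. Under our hypothesis, $T_{k-1}$ is indefinite and is not bounded by any multiple of $\sigma_{k-1}$.

We return instead to the original strategy of~\cite{A,MS}, a monotonicity formula followed by a covering argument, of which a short account is given in~\cite[Section~2]{CM}. This requires only an \textit{upper} bound for the tensor, and only after integration. We find that a second integration by parts replaces $T_{k-1}$ by $\sigma_{k-1}(I-k\,\nu\otimes\nu)$, which is at most $\sigma_{k-1}I$. For constant test tensors this is a classical type of identity, known for convex bodies as a relation between Minkowski tensors~\cite{McM}. Localizing it gives a monotonicity formula for $\sigma_{k-1}$ with the correct exponent $n-k+1$, at the price of an error term containing $\sigma_{k-2}$.

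This error is scale invariant, so it could accumulate over many scales. By induction on $k$, it is significant only near points where $M$ is thick, in the sense of having large density on a relatively large ball. We therefore apply the formula at a point of almost maximal thickness among those around which the energy is small. At such a point the errors turn out to be summable.

The same energy also controls Hardy integrals.

\begin{theorem}\label{thm_hardy}
Let $0\leq l<k\leq n-1$ and let $M$ be a $(k-1)$-convex hypersurface of $\R^{n+1}$. Then, for every $\varphi\in C^1_c(M)$,
\begin{equation}\label{hardy}
\int_M\sigma_l\,\frac{\abs{\varphi}^k}{\abs{x}^{k-l}}\,dV\leq C\,\E_k(\varphi),
\end{equation}
where $C$ depends only on $n$.
\end{theorem}

Interpolating as in~\cite{CM}, we obtain a family of Hardy-Sobolev inequalities.

\begin{corollary}\label{cor_hs}
Under the hypotheses of Theorem~\ref{thm_hardy}, let $b\in[0,1]$ and $q=b+(1-b)\frac{n-l}{n-k}$. Then
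\[
\left(\int_M\sigma_l\,\frac{\abs{\varphi}^{kq}}{\abs{x}^{b(k-l)}}\,dV\right)^{1/q}\leq C\,\E_k(\varphi),
\]
where $C$ depends only on $n$.
\end{corollary}

Our method does not give optimal constants. In particular, it does not settle the problem, recalled in~\cite[Appendix~B]{CM}, of the best constant in \eqref{closed} for $k=1$ and $n\geq3$. Nor do we know whether the case $l=0$ of \eqref{closed} holds for $k\geq2$ with no convexity at all.

\subsection{Structure of the paper}
In Section~\ref{section_ms} we prove the monotonicity formula and Theorem~\ref{thm_main}. Section~\ref{section_hardy} contains the proofs of Theorem~\ref{thm_hardy} and Corollary~\ref{cor_hs}. Appendix~\ref{appendix_newton} collects the properties of Newton tensors that we use. In Appendix~\ref{appendix_optimal} we prove Proposition~\ref{prop_optimal} and show that all the terms in \eqref{energy} are needed.

\section{The Michael-Simon and Allard inequality of order $k$}\label{section_ms}

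In this section $1\leq k\leq n-1$, $M$ is $(k-1)$-convex, and
\[
m:=n-k+1.
\]
The letter $C$ denotes constants depending only on $n$. We set $\sigma_{-1}=0$ and $T_{-1}=0$.

Distances between points of $M$ are those between their images in $\R^{n+1}$, and $B_r(y)$ is the set of points of $M$ at distance at most $r$ from $y$. We will use the Besicovitch covering theorem in the following form: if each point of a bounded set $Z\subset M$ is the center of one such ball, and the radii are bounded, then countably many of these balls cover $Z$ and no point belongs to more than $C$ of them. For a Borel set $E\subset M$ and a locally Lipschitz function $u$, we write
\[
\mu_j(E):=\int_E\sigma_j\,dV\quad(0\leq j\leq k-1),\qquad
e_k(u):=\sum_{j=0}^k\abs{\sigma_j}\abs{\nabla_Tu}^{k-j}.
\]
The $\mu_j$ are nonnegative measures. Under a dilation, $\mu_j$ scales like a length to the power $n-j$, and $e_k(u)\,dV$ like a length to the power $n-k$.

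\subsection{A monotonicity formula}
Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$.

\begin{lemma}\label{lem_mono}
Let $y\in M$ and let $w:M\to[0,1]$ be Lipschitz with compact support. Then, for every $r>0$,
\begin{equation}\label{mono}
\begin{split}
&r\frac{d}{dr}\left(r^{-m}\int_M\chi\Big(\frac{\abs{x-y}}r\Big)\,w\,\sigma_{k-1}\,dV\right)\\
&\qquad\geq-Cr^{k-n}\int_{B_r(y)\cap\{w>0\}}\big(\abs{\sigma_k}+\sigma_{k-1}\abs{\nabla_Tw}+\sigma_{k-2}\abs{\nabla_Tw}^2\big)\,dV\\
&\qquad\quad-Cr^{k-2-n}\int_{B_r(y)\cap\{w>0\}}\sigma_{k-2}\,dV.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We may take $y=0$. Write $x=x_T+p\,\nu$ with $p=x\cdot\nu$, and set
\[
\chi_r:=\chi(\abs x/r),\qquad \psi:=-\frac{\chi'(\abs x/r)}{r\abs x}\geq0.
\]
Then $\nabla_T\chi_r=-\psi x_T$ and $r\,\partial_r\chi_r=\psi\abs x^2$. Moreover, $\psi$ is smooth, vanishes outside $B_r(0)$, and satisfies $\psi\leq Cr^{-2}$ and $\abs{\nabla_T\psi}\leq Cr^{-3}$.

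We integrate the divergence of the tangent field $w\chi_rT_{k-1}x_T$. By \eqref{divTx},
\begin{equation}\label{ibp1}
\begin{split}
\int_M w\psi\,T_{k-1}x_T\cdot x_T\,dV
&=\int_M w\chi_r\,(m\sigma_{k-1}-kp\,\sigma_k)\,dV\\
&\quad+\int_M\chi_r\,T_{k-1}x_T\cdot\nabla_Tw\,dV.
\end{split}
\end{equation}
Next, we do the same with the field $w\psi p\,T_{k-2}x_T$. Since $\nabla_Tp=Ax_T$, where $A$ is the shape operator, we get
\[
\int_Mw\psi\,AT_{k-2}x_T\cdot x_T\,dV=(k-1)\int_Mw\psi p^2\sigma_{k-1}\,dV-\mathcal R,
\]
where
\[
\mathcal R:=\int_Mp\,\big((m+1)\,w\psi\,\sigma_{k-2}+T_{k-2}x_T\cdot\nabla_T(w\psi)\big)\,dV.
\]
As $T_{k-1}=\sigma_{k-1}I-AT_{k-2}$ and $\abs{x_T}^2=\abs x^2-p^2$, it follows that
\begin{equation}\label{ibp2}
\int_M w\psi\,T_{k-1}x_T\cdot x_T\,dV=\int_Mw\psi\,\sigma_{k-1}\big(\abs x^2-kp^2\big)\,dV+\mathcal R.
\end{equation}
Comparing \eqref{ibp1} and \eqref{ibp2}, we arrive at
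\begin{equation}\label{identity}
\begin{split}
&\int_Mw\,\big(\psi\abs x^2-m\chi_r\big)\,\sigma_{k-1}\,dV=k\int_Mw\psi p^2\sigma_{k-1}\,dV\\
&\hspace{2.5cm}-k\int_Mw\chi_r\,p\,\sigma_k\,dV+\int_M\chi_r\,T_{k-1}x_T\cdot\nabla_Tw\,dV-\mathcal R.
\end{split}
\end{equation}

The left-hand side of \eqref{identity} is $r^m$ times that of \eqref{mono}, and the first term on the right is nonnegative. The remaining integrands vanish almost everywhere outside $B_r(0)\cap\{w>0\}$. By \eqref{Tlow} and \eqref{Ttop}, they are bounded by $C$ times
\[
r\abs{\sigma_k}+r\Big(\sigma_{k-1}+\sqrt{\sigma_{k-2}\abs{\sigma_k}}\Big)\abs{\nabla_Tw}+\frac{\sigma_{k-2}}r+\sigma_{k-2}\abs{\nabla_Tw}.
\]
Finally, we use $\sqrt{\sigma_{k-2}\abs{\sigma_k}}\abs{\nabla_Tw}\leq\abs{\sigma_k}+\sigma_{k-2}\abs{\nabla_Tw}^2$ and $\abs{\nabla_Tw}\leq r^{-1}+r\abs{\nabla_Tw}^2$.
\end{proof}

\subsection{Sets of low density}
The following proposition is the core of the paper. It bounds the size of the set where $M$ has low density at a given scale.

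\begin{proposition}\label{prop_low}
There exist $\e_k\in(0,1)$ and $C$, depending only on $n$ and $k$, with the following property. Let $u$ be a locally Lipschitz function on $M$ such that $U:=\{u>0\}$ has compact closure in $M$, and let $R>0$. Let $Z\subset\{u\geq1\}$ and $W\subset M$ be Borel sets such that, for every $z\in Z$,
\begin{equation}\label{low}
B_R(z)\cap U\subset W\qquad\text{and}\qquad\sum_{j=0}^{k-1}R^{j-n}\mu_j\big(B_R(z)\cap U\big)\leq\e_k.
\end{equation}
Then
\begin{equation}\label{low_concl}
\mu_j(Z)\leq CR^{k-j}\int_We_k(u)\,dV\qquad\text{for }0\leq j\leq k-1.
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction on $k$. If $k\geq2$, we assume the result for $k-1$. If $k=1$, no inductive hypothesis is needed and Steps 3 and 4 below are to be skipped.

After a dilation, and replacing $u$ by $4u$, we may assume that $R=4$ and $Z\subset\{u\geq4\}$. We set
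\[
\beta:=\frac1{12k},\qquad\gamma:=\frac\beta2,\qquad N:=2^{1/\beta},
\]
so that $N\geq2$ and $(Nr)^\beta=2r^\beta$. Three small constants $\delta$, $\eta\leq\delta$, and $\e_k\leq\delta$ will be chosen, in this order, depending only on $n$ and $k$. In Steps 2 to 5, $C$ is independent of all three.

\smallskip
\textit{Step 1. Reduction to a claim at one point.}
Fix $x_0\in Z$. For $y\in B_2(x_0)$, $t\geq1$, and $0<r\leq1$, define
\begin{gather*}
D(y,t,r):=B_r(y)\cap\{u>t-r^\beta\},\\
\theta_j(y,t,r):=r^{j-n}\mu_j\big(D(y,t,r)\big),\qquad\Theta:=\sum_{j=0}^{k-1}\theta_j.
\end{gather*}
The sets $D(y,t,r)$ increase with $r$ and lie in $B_4(x_0)\cap U$. Hence \eqref{low} gives
\begin{equation}\label{top}
\Theta(y,t,r)\leq(4/r)^n\e_k.
\end{equation}
We measure the thickness of $M$ at $(y,t)$ by
\[
\tau(y,t):=\sup\{r\in(0,1]:\Theta(y,t,r)\geq\delta\},
\]
with $\tau(y,t)=0$ if there is no such $r$. If $\tau=\tau(y,t)>0$, then
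\begin{equation}\label{tau}
\Theta(y,t,\tau)\geq\delta\qquad\text{and}\qquad\Theta(y,t,r)<\delta\quad\text{for }\tau<r\leq1.
\end{equation}
The first inequality holds because $\Theta(y,t,r)\leq(\tau/r)^n\Theta(y,t,\tau)$ for $r\leq\tau$. By \eqref{top}, we can take $\e_k$ so small that always $\tau(y,t)\leq N^{-2}$.

Since $u(x_0)\geq4$, $u$ is Lipschitz near $x_0$, and $\beta<1$, the set $D(x_0,4,r)$ contains the geodesic ball of radius $r$ about $x_0$ when $r$ is small. Thus $\liminf_{r\to0}\theta_0(x_0,4,r)$ is at least the volume of the unit ball of $\R^n$. Taking $\delta$ below this value, we have $\tau(x_0,4)>0$. Finally, for all $r>0$, let
\[
\lambda(y,r):=r^{k-n}\int_{B_r(y)\cap B_4(x_0)\cap U}e_k(u)\,dV.
\]
We claim that
\begin{equation}\label{claim}
\lambda(x_0,\rho)>\eta\rho\qquad\text{for some }\rho\in\big(\tau(x_0,4),4\big].
\end{equation}

This claim implies the proposition. Indeed, $\mu_j(B_\rho(x_0)\cap Z)\leq C\rho^{n-j}$ for $j\leq k-1$, by \eqref{tau} if $\rho\leq1$ and by \eqref{low} if $\rho>1$. Since $n-j\geq n-k+1$ and $\rho\leq4$, \eqref{claim} yields
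\[
\mu_j\big(B_\rho(x_0)\cap Z\big)\leq C\rho^{n-k+1}\leq\frac C\eta\int_{B_\rho(x_0)\cap U}e_k(u)\,dV.
\]
Every $x_0\in Z$ is the center of such a ball, and the Besicovitch theorem gives \eqref{low_concl}.

\smallskip
\textit{Step 2. Choice of a thickest point.}
Suppose that \eqref{claim} fails. Since $\lambda(x_0,r)\leq\lambda(x_0,4)$ for $r\geq4$, we then have $\lambda(x_0,r)\leq\eta r$ for all $r>\tau(x_0,4)$. We call a pair $(y,t)\in B_2(x_0)\times[1,\infty)$ \textit{admissible} if $\tau=\tau(y,t)>0$ and
\begin{gather}
\abs{y-x_0}\leq\tau^\gamma,\qquad t\geq4-\tau^\gamma,\label{adm1}\\
\lambda(y,r)\leq\eta\,\big(r+\tau^{1/3}\big)\qquad\text{for all }r>\tau.\label{adm2}
\end{gather}
The pair $(x_0,4)$ is admissible. From now on, $(y,t)$ is a fixed admissible pair whose thickness $\tau=\tau(y,t)$ exceeds half the supremum over all admissible pairs. Thus,
\begin{equation}\label{maximal}
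\text{no pair }(z,t')\text{ with }\tau(z,t')\geq2\tau\text{ is admissible.}
\end{equation}
We abbreviate $D(r)=D(y,t,r)$, $\theta_j(r)=\theta_j(y,t,r)$, and $\Theta(r)=\Theta(y,t,r)$. Note that $y\in B_1(x_0)$, $t\geq3$, and
\begin{equation}\label{lambda}
\lambda(y,r)\leq2\eta\,r^{1/3}\qquad\text{for }\tau<r\leq1.
\end{equation}

\smallskip
\textit{Step 3. The lower order densities are small.}
Let $\tau\leq r\leq1/N$ and $0<s\leq r$. Put
\[
t':=t-2r^\beta\geq1,\qquad v:=r^{-\beta}(u-t').
\]
Then $\{v>0\}=\{u>t'\}\subset U$ and $D(r)\subset\{v>1\}$. Moreover,
\begin{equation}\label{inclusion}
B_s(z)\cap\{u>t'\}\subset D(Nr)\qquad\text{for all }z\in D(r).
\end{equation}
Consider the Borel set
\[
Y_s:=\Big\{z\in D(r):\ \sum_{j=0}^{k-2}s^{j-n}\mu_j\big(B_s(z)\cap\{u>t'\}\big)\leq\e_{k-1}\Big\}.
\]
The inductive hypothesis, applied to $v$ at scale $s$, gives
\[
\mu_j(Y_s)\leq Cs^{k-1-j}\int_{D(Nr)}e_{k-1}(v)\,dV\qquad\text{for }j\leq k-2.
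\]
Since $g^a\leq r^{-a}+rg^{a+1}$ for all $g,a\geq0$, and $r\leq1$, we have
\[
e_{k-1}(v)\leq\sum_{j=0}^{k-1}r^{j+1-k}\sigma_j+r^{1-k\beta}e_k(u).
\]
Therefore, by \eqref{tau} and \eqref{lambda},
\[
r^{-m}\int_{D(Nr)}e_{k-1}(v)\,dV\leq C\,\Theta(Nr)+Cr^{-k\beta}\lambda(y,Nr)\leq C(\delta+\eta)\leq C\delta.
\]
We conclude that
\begin{equation}\label{thin}
r^{j-n}\mu_j(Y_s)\leq C\delta\Big(\frac sr\Big)^{k-1-j}\leq C\delta\,\frac sr\qquad\text{for }j\leq k-2.
\end{equation}

We first use \eqref{thin} with $s=N(\delta/\e_{k-1})^{1/n}r$. We require $\delta\leq N^{-n}\e_{k-1}$, so that $s\leq r$. By \eqref{inclusion}, the sum in the definition of $Y_s$ is at most $(Nr/s)^n\Theta(Nr)\leq\e_{k-1}$. Hence $Y_s=D(r)$, and
\begin{equation}\label{crude}
\sum_{j=0}^{k-2}\theta_j(r)\leq C\delta^{1+\frac1n}\qquad\text{for }\tau\leq r\leq1/N.
\end{equation}

\smallskip
\textit{Step 4. The density of $\sigma_{k-2}$ is summable over scales.}
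We now show that
\begin{equation}\label{fine}
\theta_{k-2}(r)\leq C\delta\,\Big(\Big(\frac\tau r\Big)^{1/6}+r^{1/2}\Big)\qquad\text{for }\tau\leq r\leq1/N.
\end{equation}
Let $L\geq N$ be a large constant depending only on $n$ and $k$. If $r<L\tau$ or $r>1/L$, then \eqref{fine} follows from \eqref{crude}. So assume that $L\tau\leq r\leq1/L$, let $t'$ be as in Step 3, and choose
\[
s:=\max\big\{(\tau r)^{1/2},\,r^{3/2}\big\}\leq r.
\]
Since $s\geq L^{1/2}\tau$ and $s\geq r^{3/2}$, for $L$ large we have
\begin{equation}\label{room}
s\geq2\tau,\qquad\tau^\gamma+2r^\beta\leq s^\gamma,\qquad2^{n+2}\big(r+\tau^{1/3}\big)\leq s^{1/3}.
\end{equation}

Let $z\in D(r)\setminus Y_s$. Then $z\in B_2(x_0)$ and $\Theta(z,t',s)>\e_{k-1}\geq\delta$. Thus $\tau':=\tau(z,t')\geq s\geq2\tau$, and $(z,t')$ is not admissible by \eqref{maximal}. However, it satisfies \eqref{adm1}, because both $\abs{z-x_0}$ and $4-t'$ are at most $\tau^\gamma+2r^\beta\leq s^\gamma$. It also satisfies the inequality in \eqref{adm2} at all radii $\rho\geq r$. Indeed, $B_\rho(z)\subset B_{\rho+r}(y)$, and so
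\begin{equation*}
\begin{split}
\lambda(z,\rho)&\leq\Big(1+\frac r\rho\Big)^n\lambda(y,\rho+r)\leq\eta\,\Big(1+2^n\frac r\rho\Big)\big(\rho+r+\tau^{1/3}\big)\\
&\leq\eta\,\Big(\rho+2^{n+2}\big(r+\tau^{1/3}\big)\Big)\leq\eta\,\big(\rho+s^{1/3}\big).
\end{split}
\end{equation*}
Consequently, \eqref{adm2} fails for $(z,t')$ at some radius $\rho=\rho(z)\in(\tau',r)$. At this radius we have $\lambda(z,\rho)>\eta s^{1/3}$ and, by \eqref{tau}, $\Theta(z,t',\rho)<\delta$. Since $B_\rho(z)\cap D(r)\subset D(z,t',\rho)$, we deduce that
\[
\mu_{k-2}\big(B_\rho(z)\cap D(r)\big)\leq\delta\rho^{n-k+2}\leq\frac{\delta r^2}{\eta s^{1/3}}\int_{B_\rho(z)\cap B_4(x_0)\cap U}e_k(u)\,dV.
\]
All these balls lie in $B_{2r}(y)$. By the Besicovitch theorem and \eqref{adm2},
\[
r^{k-2-n}\mu_{k-2}\big(D(r)\setminus Y_s\big)\leq\frac{C\delta}{\eta s^{1/3}}\,\lambda(y,2r)\leq C\delta\,\frac{r+\tau^{1/3}}{s^{1/3}}\leq C\delta\,\Big(r^{1/2}+\Big(\frac\tau r\Big)^{1/6}\Big).
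\]
Adding \eqref{thin}, where now $s/r\leq(\tau/r)^{1/2}+r^{1/2}$, we obtain \eqref{fine}.

Taking the geometric mean of \eqref{crude} and \eqref{fine} and integrating, we get
\begin{equation}\label{dini}
\int_\tau^{1/N}\theta_{k-2}(r)\,\frac{dr}r\leq C\delta^{1+\frac1{2n}}.
\end{equation}

\smallskip
\textit{Step 5. Conclusion.}
For $\delta$ small, \eqref{tau} and \eqref{crude} give
\begin{equation}\label{start}
\theta_{k-1}(\tau)\geq\delta/2.
\end{equation}
When $k=1$, \eqref{start} is immediate, and \eqref{dini} holds with $\theta_{-1}=0$.

Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,-1]$ and $\zeta=1$ on $[-1/2,\infty)$. For $0<r\leq1$ define
\[
w_r:=\zeta\Big(\frac{u-t}{r^\beta}\Big),\qquad I(r):=r^{-m}\int_M\chi\Big(\frac{\abs{x-y}}r\Big)\,w_r\,\sigma_{k-1}\,dV.
\]
The function $w_r$ has compact support, and $B_r(y)\cap\{w_r>0\}\subset D(r)$. Also, $\abs{\nabla_Tw_r}\leq Cr^{-\beta}\abs{\nabla_Tu}$, and $\partial_rw_r\geq0$ because $\zeta'$ vanishes on $[0,\infty)$. Hence Lemma~\ref{lem_mono} and \eqref{lambda} give, for $\tau<r\leq1$,
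\[
rI'(r)\geq-Cr^{-2\beta}\lambda(y,r)-C\theta_{k-2}(r)\geq-C\eta\,r^{1/6}-C\theta_{k-2}(r).
\]
We integrate this from $N\tau$ to $1/N$. For $r=N\tau$ both cut-off functions equal $1$ on $D(\tau)$, so that $I(N\tau)\geq N^{-m}\theta_{k-1}(\tau)$. On the other hand, $I(1/N)\leq\theta_{k-1}(1/N)$. Using \eqref{top}, \eqref{dini}, and \eqref{start}, we find
\[
(4N)^n\e_k\geq\frac{\delta}{2N^m}-C\delta^{1+\frac1{2n}}-C\eta.
\]
We choose first $\delta$, and then $\eta$, so that the right-hand side is at least $\delta/(4N^m)$. Taking $\e_k$ small enough then gives a contradiction. This proves \eqref{claim} and the proposition.
\end{proof}

\subsection{The Sobolev inequality}
It remains to apply Proposition~\ref{prop_low} to dyadic truncations of $\varphi$, following the method of Maz'ya~\cite{Maz}.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
For $i\in\mathbb Z$, let
\[
U_i:=\{\abs\varphi>2^i\},\qquad L_i:=\max_{0\leq j\leq k-1}\mu_j(U_i)^{\frac1{n-j}},\qquad u_i:=\min\{1,\,2^{1-i}\abs\varphi-1\}.
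\]
Then $\{u_i>0\}=U_{i-1}$ and $u_i=1$ on $U_i$. The numbers $L_i$ are bounded, and they vanish for large $i$. Set $E_i:=\int_{U_{i-1}}e_k(u_i)\,dV$.

If $U_{i-1}$ is not empty, we apply Proposition~\ref{prop_low} with $u=u_i$, $Z=U_i$, $W=U_{i-1}$, and $R=kL_{i-1}/\e_k$. This choice of $R$ guarantees \eqref{low}. For an index $j$ realizing the maximum in $L_i$, we obtain $L_i^{n-j}\leq CL_{i-1}^{k-j}E_i$. Raising this to the power $(n-k)/(n-j)$ and using Young's inequality,
\[
L_i^{n-k}\leq C\big(L_{i-1}^{n-k}\big)^{\frac{k-j}{n-j}}E_i^{\frac{n-k}{n-j}}\leq2^{-k-1}L_{i-1}^{n-k}+CE_i.
\]
The resulting bound is trivial if $U_{i-1}$ is empty. We multiply it by $2^{ik}$ and sum in $i$. The series $S:=\sum_i2^{ik}L_i^{n-k}$ converges, and we get $S\leq S/2+C\sum_i2^{ik}E_i$.

Now, $\nabla_Tu_i=0$ almost everywhere in $U_i$. In $U_{i-1}\setminus U_i$ we have $\abs{\nabla_Tu_i}\leq2^{1-i}\abs{\nabla_T\varphi}$ and $2^i\leq2\abs\varphi$. Thus
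\[
2^{ik}E_i\leq2^{ik}\int_{U_{i-1}}\abs{\sigma_k}\,dV+C\sum_{j=0}^{k-1}\int_{U_{i-1}\setminus U_i}\sigma_j\abs\varphi^j\abs{\nabla_T\varphi}^{k-j}\,dV.
\]
Since the sum of $2^{ik}$ over the indices $i$ with $\abs\varphi>2^{i-1}$ is at most $C\abs\varphi^k$, it follows that $S\leq C\,\E_k(\varphi)$. Finally, with $q=(n-l)/(n-k)>1$,
\[
\int_M\sigma_l\abs\varphi^{kq}\,dV\leq\sum_i2^{(i+1)kq}\mu_l(U_i)\leq C\sum_i\big(2^{ik}L_i^{n-k}\big)^q\leq CS^q.
\]
This is \eqref{main}.
\end{proof}

\section{Hardy and Hardy-Sobolev inequalities of order $k$}\label{section_hardy}

The Hardy inequality does not need the sharp exponent in the monotonicity formula, and a pointwise upper bound for the Newton tensors is enough. We obtain it from a dichotomy: either a small shift of the principal curvatures makes them $k$-convex, or $\abs{\sigma_k}$ dominates all the other terms.

\begin{proof}[Proof of Theorem~\ref{thm_hardy}]
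Let $\delta\in(0,1)$, and write $C_\delta$ for constants depending only on $n$ and $\delta$.

\smallskip
\textit{Step 1.} We show that, at every point with $r:=\abs x>0$ and for $0\leq j\leq k-1$,
\begin{equation}\label{pointwise}
(k-j)\,T_j\leq\Big(\frac kn(n-j)\,\sigma_j+C\delta\sum_{i<j}r^{i-j}\sigma_i+C_\delta\,r^{k-j}\abs{\sigma_k}\Big)I.
\end{equation}
Let $s=\delta/r$ and $\tilde A=A+sI$. The symmetric functions and the Newton tensors of $\tilde A$ are
\[
\tilde\sigma_j=\sum_{i\leq j}\binom{n-i}{j-i}s^{j-i}\sigma_i,\qquad\tilde T_j=\sum_{i\leq j}\binom{n-1-i}{j-i}s^{j-i}\,T_i.
\]
In particular $\tilde\sigma_1,\dots,\tilde\sigma_{k-1}\geq0$, and $\tilde T_j\geq T_j$ for $j\leq k-1$ by \eqref{Tlow}. If $\tilde\sigma_k\geq0$, then \eqref{pointwise} follows from \eqref{Tcone} applied to $\tilde A$. If $\tilde\sigma_k<0$, then $s^{k-i}\sigma_i\leq\abs{\sigma_k}$ for all $i<k$. In this case \eqref{Tlow} and \eqref{Ttop} give $\abs{T_j}\leq Cs^{j-k}\abs{\sigma_k}$, and \eqref{pointwise} holds again.

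\smallskip
\textit{Step 2.} For $0\leq j\leq k$, let
\[
a_j:=\int_M\abs{\sigma_j}\abs\varphi^kr^{j-k}\,dV.
\]
These integrals are finite because $k<n$, and $a_k\leq\E_k(\varphi)$. For $j\leq k-1$, we integrate the divergence of $\abs\varphi^kr^{j-k}\,T_jx_T$. The singularity at the origin gives no contribution, since the flux through a small geodesic sphere of radius $\rho$ about a preimage of the origin is $O(\rho^{n-k+j})$. By \eqref{divTx},
\begin{equation*}
\begin{split}
&\int_M\abs\varphi^kr^{j-k}\Big((n-j)\,\sigma_j-(k-j)\,\frac{T_jx_T\cdot x_T}{r^2}\Big)\,dV\\
&\hspace{2.5cm}\leq(j+1)\,a_{j+1}+k\int_M\abs{T_j}\abs\varphi^{k-1}\abs{\nabla_T\varphi}r^{j+1-k}\,dV.
\end{split}
\end{equation*}

The last integral is at most $C\delta a_j+C_\delta\,\E_k(\varphi)$. For $j\leq k-2$, this follows from \eqref{Tlow} and Young's inequality, in the form
\[
\abs\varphi^{k-1}\abs{\nabla_T\varphi}r^{j+1-k}\leq\delta\abs\varphi^kr^{j-k}+C_\delta\abs\varphi^j\abs{\nabla_T\varphi}^{k-j}.
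\]
For $j=k-1$, it follows from \eqref{Ttop} and the Cauchy-Schwarz inequality. Using \eqref{pointwise} and $k/n<1$, we deduce that
\[
a_j\leq Ca_{j+1}+C\delta\sum_{i<k}a_i+C_\delta\,\E_k(\varphi)\qquad\text{for }0\leq j\leq k-1.
\]
Iterating from $j=k-1$ down to $j=0$, we get $\sum_{i<k}a_i\leq C\delta\sum_{i<k}a_i+C_\delta\,\E_k(\varphi)$. Choosing $\delta$ so that $C\delta\leq1/2$ proves \eqref{hardy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_hs}]
By H\"older's inequality for the measure $\sigma_l\,dV$,
\[
\int_M\sigma_l\,\frac{\abs{\varphi}^{kq}}{\abs{x}^{b(k-l)}}\,dV\leq\left(\int_M\sigma_l\,\frac{\abs\varphi^k}{\abs x^{k-l}}\,dV\right)^b\left(\int_M\sigma_l\abs\varphi^{k\frac{n-l}{n-k}}\,dV\right)^{1-b}.
\]
Theorems~\ref{thm_hardy} and~\ref{thm_main} bound the right-hand side by $C\,\E_k(\varphi)^q$.
\end{proof}

\appendix

\section{Notation for Newton tensors}\label{appendix_newton}

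Let $A=d\nu$ be the shape operator of $M$, with eigenvalues $\kappa=(\kappa_1,\dots,\kappa_n)$. With this convention, a sphere has positive curvatures for the outer normal. The Newton tensors are defined by $T_0=I$ and $T_j=\sigma_jI-AT_{j-1}$. They are symmetric, with eigenvalues $\sigma_j(\kappa|i)$, where $(\kappa|i)\in\R^{n-1}$ is obtained from $\kappa$ by deleting $\kappa_i$. They satisfy
\[
\tr T_j=(n-j)\,\sigma_j,\qquad\tr(AT_j)=(j+1)\,\sigma_{j+1},
\]
and they are divergence free by the Codazzi equations; see Reilly~\cite{R}. If $x=x_T+p\,\nu$ is the position vector, then $\nabla_Tp=Ax_T$ and the covariant derivative of $x_T$ is $I-pA$. Hence
\begin{equation}\label{divTx}
\divT(T_jx_T)=(n-j)\,\sigma_j-(j+1)\,p\,\sigma_{j+1}.
\end{equation}

Let $\Gamma_k=\{\kappa:\sigma_1,\dots,\sigma_k>0\}$ be the G\aa rding cone. If $\sigma_1,\dots,\sigma_k\geq0$ at $\kappa$, then $\kappa+s(1,\dots,1)\in\Gamma_k$ for every $s>0$, so that $\kappa\in\overline\Gamma_k$. We use the standard fact~\cite{CNS} that $\sigma_j(\kappa|i)>0$ for $\kappa\in\Gamma_k$ and $j\leq k-1$. Together with the formula for the trace, it shows that
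\begin{equation}\label{Tlow}
0\leq T_j\leq(n-j)\,\sigma_jI\qquad\text{if }\kappa\in\overline\Gamma_{k-1}\text{ and }j\leq k-2.
\end{equation}
We need two further consequences of Newton's inequalities.

\begin{lemma}
Let $1\leq k\leq n-1$. If $\kappa\in\overline\Gamma_{k-1}$, then
\begin{equation}\label{Ttop}
\abs{T_{k-1}}\leq C\Big(\sigma_{k-1}+\sqrt{\sigma_{k-2}\abs{\sigma_k}}\Big).
\end{equation}
If $\kappa\in\overline\Gamma_k$, then
\begin{equation}\label{Tcone}
(k-j)\,T_j\leq\frac kn\,(n-j)\,\sigma_jI\qquad\text{for }0\leq j\leq k-1.
\end{equation}
\end{lemma}

\begin{proof}
The cases $k=1$ of \eqref{Ttop} and $j=0$ of \eqref{Tcone} are trivial. Fix $i$ and write $\sigma_j'=\sigma_j(\kappa|i)$, so that $\sigma_j=\sigma_j'+\kappa_i\sigma_{j-1}'$.

Newton's inequality, which is valid for all real vectors, gives $\sigma_{k-2}'\sigma_k'\leq\frac{k-1}k(\sigma_{k-1}')^2$. Therefore
\[
\frac1k(\sigma_{k-1}')^2\leq(\sigma_{k-1}')^2-\sigma_{k-2}'\sigma_k'=\sigma_{k-1}'\sigma_{k-1}-\sigma_{k-2}'\sigma_k.
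\]
Since $0\leq\sigma_{k-2}'\leq n\sigma_{k-2}$ by \eqref{Tlow}, we obtain \eqref{Ttop}.

To prove \eqref{Tcone}, by continuity we may assume that $\kappa\in\Gamma_k$. Set $q_j=\sigma_j'/\sigma_{j-1}'$ for $1\leq j\leq k$. Newton's inequalities in $n-1$ variables state that $jq_j/(n-j)$ is nonincreasing in $j$ in this range, and $\sigma_k>0$ means that $\kappa_i>-q_k$. Hence, for $1\leq j\leq k-1$,
\[
\sigma_j\geq\sigma_j'\Big(1-\frac{q_k}{q_j}\Big)\geq\sigma_j'\Big(1-\frac{j(n-k)}{k(n-j)}\Big)=\frac{n(k-j)}{k(n-j)}\,\sigma_j'.\qedhere
\]
\end{proof}

\section{Optimality of the hypothesis and of the energy}\label{appendix_optimal}

\begin{proof}[Proof of Proposition~\ref{prop_optimal}]
We add fine ripples to a thin convex body. Write $\R^{n+1}=\R^d\times\R^{k-1}$, with $d=n-k+2$ and coordinates $(y,z)$. Let $g$ be smooth, convex, and nondecreasing on $[0,\infty)$, with $g=0$ on $[0,1]$ and $g(2)=1$. For $0<\rho<1$, the set
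\[
K_\rho:=\{(y,z):\ g(\abs y)+\rho^{-2}\abs z^2\leq1\}
\]
is a smooth convex body contained in a fixed ball. By the monotonicity of quermassintegrals under inclusion~\cite{Sch}, $\int_{\partial K_\rho}\sigma_k\,dV\leq C$ uniformly in $\rho$.

The boundary of $K_\rho$ contains the cylinder $\{\abs y<1,\ \abs z=\rho\}$. Fix a nonzero smooth function $\xi$ with compact support in $\{\abs y<1\}$ and $0\leq\xi\leq1$. For $\omega$ large, we replace the cylinder by $\{\abs y<1,\ \abs z=h(y)\}$, where
\[
h(y):=\rho+\frac{\xi(y)\cos(\omega y_1)}{k\rho\,\omega^2}.
\]
This gives a closed embedded hypersurface $M_{\rho,\omega}$.

Keep $\rho$ fixed, let $\omega\to\infty$, and put $a:=k^{-1}\xi(y)\cos(\omega y_1)$. Then, uniformly, $h\to\rho$, $\nabla h\to0$, and $D^2h+\rho^{-1}a\,e_1\otimes e_1\to0$. Thus, up to an error that tends to zero uniformly, the principal curvatures of the modified part are
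\[
\rho^{-1}\big(\underbrace{1,\dots,1}_{k-2},\,a,\,0,\dots,0\big).
\]
Since $\abs a\leq1/k$, for this vector and $1\leq j\leq k-2$ we have
\[
\rho^j\sigma_j=\binom{k-2}j+\binom{k-2}{j-1}a\geq\frac2k\binom{k-2}j>0,
\]
while $\sigma_{k-1}=\rho^{1-k}a$ and $\sigma_k=0$. The area element of the modified part is asymptotic to $\rho^{k-2}\,dy$ times the measure of the unit sphere $S^{k-2}$.

Hence, for $\omega=\omega(\rho)$ large enough, $M_{\rho,\omega}$ is $(k-2)$-convex, $\int\abs{\sigma_k}\,dV\leq C+1$, and the integral of the positive part of $\sigma_{k-1}$ is at least $c/\rho$, with $c>0$ independent of $\rho$. We conclude by letting $\rho\to0$.
\end{proof}

Finally, no term can be removed from the energy \eqref{energy} if \eqref{main} is to hold for every $l<k$, even on convex hypersurfaces. The term $j=k$ is the only one that survives when $M$ is a sphere and $\varphi\equiv1$. For $j<k$, take $l=j$, let $M$ be the product of $\R^{n-j}$ with a $j$-dimensional sphere of radius $\rho$, and let $\varphi$ be a fixed nonzero test function of the flat variables. The left-hand side of \eqref{main} is then a positive number independent of $\rho$. The terms of $\E_k(\varphi)$ with index greater than $j$ vanish, and those with index smaller than $j$ tend to zero with $\rho$.

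\end{document}
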